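# The discrete spherical maximal theorem in four dimensions, and sharp exponents in higher dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the discrete spherical maximal operator on $\mathbb Z^4$, taken over all squared radii not divisible by 4, is bounded on $\ell^p$ for $p>4+\sqrt2$. This gives a pointwise ergodic theorem for spheres in $\mathbb Z^4$. We also determine the region of sparse bounds, up to its boundary, for $d\ge6$. We find the exact exponent for lacunary radii for $d\ge4$, and we prove the weak type endpoint estimate for $d\ge5$.

## 1. Results

Let $d\ge4$, let $r_d(n)=\#\{v\in\mathbb Z^d:|v|^2=n\}$, and put
$$A_nf(x)=\frac1{r_d(n)}\sum_{|v|^2=n}f(x+v),\qquad A_*f=\sup_n|A_nf|.$$
**When $d=4$ we always assume $4\nmid n$.** Some restriction is needed because $r_4(4^k)=24$. With this convention $r_d(n)\gtrsim n^{d/2-1}$.

Magyar, Stein and Wainger [MSW] proved that $A_*$ is bounded on $\ell^p$ for $p>d/(d-2)$ when $d\ge5$. For $d=4$, boundedness is conjectured for $p>2$ [H2, Conjecture 1]. The known results there concern thin sequences of radii [H1, AM], or estimates $\ell^p\to\ell^q$ with $q>p$ [H2]. To my knowledge, boundedness on $\ell^p(\mathbb Z^4)$ was not known for any finite $p$.

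**Theorem A.** *For $d=4$, the operator $A_*$ is bounded on $\ell^p(\mathbb Z^4)$ for every $p>4+\sqrt2$.*

As a consequence, Magyar's ergodic theorem [M1] extends to four dimensions.

**Corollary.** *Let $\mathbb Z^4$ act on a probability space by measure-preserving maps $T^v$, with every subgroup $s\mathbb Z^4$, $s\ge1$, acting ergodically. If $f\in L^p$ and $p>4+\sqrt2$, then $r_4(n)^{-1}\sum_{|v|^2=n}f\circ T^v\to\int f$ almost everywhere as $n\to\infty$ with $4\nmid n$.*

The major arc analysis behind Theorem A also leads to three sharp results.

Write $\langle f\rangle_{E,p}=(|E|^{-1}\sum_E|f|^p)^{1/p}$. A family of cubes is *sparse* if its members $E$ contain pairwise disjoint subsets of size greater than $|E|/4$. A *$(p,q)$ sparse bound* is the inequality
$$\langle A_*f,|g|\rangle\lesssim\sup_{\mathcal S\text{ sparse}}\sum_{E\in\mathcal S}|E|\langle f\rangle_{E,p}\langle g\rangle_{E,q}.$$
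Kesler, Lacey and Mena [KLM1] proved this for $(1/p,1/q)$ inside a quadrilateral whose right edge ends at $(\frac{d-2}d,\frac{d-2}d)$. They conjectured that this region is sharp. It is not, in any dimension $d\ge5$.

**Theorem B.** *Let $d\ge5$, $\nu=\min(d/2,d-3)$, $1<p,q<\infty$ and $1/p+1/q>1$. The $(p,q)$ sparse bound holds if*
$$\frac1p<\frac{d-2}d\quad\text{and}\quad\frac1{\nu p}+\frac1q<1.$$
*It fails if $\frac1p>\frac{d-2}d$ or $\frac2{dp}+\frac1q>1$. Thus for $d\ge6$ the region is sharp up to its boundary.*

For lacunary sequences $(n_k)$, boundedness of $\sup_k|A_{n_k}f|$ was known for $p>\frac{d-2}{d-3}$ and $d\ge5$ [KLM2, CH]. The preprint [AM] gives $p>\frac{d+1}{d-1}$. Examples due to Zienkiewicz and Hughes rule out $p<\frac d{d-1}$ [CH]. The best exponent is asked for in [KLM2], and Hughes [H3] conjectured that it is $\frac d{d-1}$. The next theorem answers the question and disproves that conjecture.

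**Theorem C.** *Let $d\ge4$. The operator $\sup_k|A_{n_k}f|$ is bounded on $\ell^p$ for every lacunary sequence $(n_k)$ if and only if $p>\frac{d-1}{d-2}$.*

At $p=d/(d-2)$, Ionescu [I] proved a restricted weak type estimate. We remove the restriction to indicator functions.

**Theorem D.** *For $d\ge5$, the operator $A_*$ maps $\ell^{d/(d-2)}$ to $\ell^{d/(d-2),\infty}$.*

I do not settle the range $2<p\le4+\sqrt2$ in Theorem A, or the sharp region for $d=5$ in Theorem B.

**The idea of Theorem A.** In $\mathbb Z^4$, the $\ell^2$ bound for the minor arcs does not decay with the scale $\Lambda$, so it cannot be summed over scales. We obtain decay by cutting each sphere into parallel circles. A typical lattice point of the sphere lies on a circle with a power of $\log\Lambda$ lattice points, related to each other by conjugating Gaussian primes. We show that a minor arc function takes almost independent values at these points. Hence the proportion of circles on which it is biased is smaller than any power of $1/\log\Lambda$. A Kakeya-type inequality then shows that very few spheres contain many biased circles, however the radii are chosen.

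**Notation.** The letters $\Lambda,Q,J,S$ denote powers of 2, and $\ell$ denotes a prime. Put $\lambda=\sqrt n$ and $L=\log\Lambda$. We write $n\sim\Lambda^2$ for $\Lambda\le\lambda<2\Lambda$, and $A^*_\Lambda f=\sup_{n\sim\Lambda^2}|A_nf|$. Finitely many $n$ never matter, so $\Lambda$ is always large. The number $\epsilon>0$ is arbitrary, while $\delta>0$ is some small constant. We write $e(\theta)=e^{2\pi\mathrm i\theta}$ and $\|\theta\|=\operatorname{dist}(\theta,\mathbb Z)$. In each dimension, $\phi$ is a radial Schwartz function with $1_{|\xi|\le1}\le\hat\phi\le1_{|\xi|\le2}$, and $\hat\phi_t(\xi)=\hat\phi(t\xi)$. Finally,
$$\mathfrak M(N)=\{\theta\in\mathbb T:\|q\theta\|\le N/\Lambda\text{ for some }1\le q\le N\}.$$

## 2. The circle method

### Quoted results

Let $\sigma_\lambda$ be normalized surface measure on the sphere of radius $\lambda$. Let $c_q$ be the Ramanujan sum, so that $|c_q(m)|\le(q,m)$. Put $c_{n,q}(y)=c_q(|y|^2-n)$. The Fourier coefficients of this periodic function are
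$$\hat c_{n,q}(\beta)=\sum_{(a,q)=1}e(-an/q)\,G(a/q,\beta),\qquad\beta\in q^{-1}\mathbb Z^d.$$
Here $G(a/q,\beta)$ is the mean of $e(a|y|^2/q-\beta\cdot y)$, and $|G|\lesssim q^{-d/2}$. Put $\gamma_n=\pi^{d/2}n^{d/2-1}/(\Gamma(d/2)r_d(n))\lesssim1$.

**(T1) Kloosterman refinement** ([M2]; see [H1] and [HY, §3]). For a fixed smooth $\Psi$, equal to 1 on $(-\frac18,\frac18)^d$ and supported in $(-\frac14,\frac14)^d$,
$$\hat A_n(\xi)=\gamma_n\sum_{q\le\lambda}\sum_\beta\hat c_{n,q}(\beta)\Psi(q(\xi-\beta))\hat\sigma_\lambda(\xi-\beta)+O(\lambda^{(3-d)/2+\epsilon}).$$
Moreover, Weil's bound gives $\sum_{q\ge X}\sup_\beta|\hat c_{n,q}(\beta)|\lesssim n^\epsilon X^{-1/2+\epsilon}$.

**(T2) Euclidean estimates** [B]. Put $\sigma^1_\lambda=\sigma_\lambda*\phi_\lambda$, and $\sigma_\lambda^J=\sigma_\lambda*(\phi_{\lambda/J}-\phi_{2\lambda/J})$ for $J>1$. Then $|\sigma^J_\lambda(y)|\lesssim_DJ\lambda^{-d}(1+|y|/\lambda)^{-D}$. The operator $\sup_\lambda|\sigma_\lambda^J*F|$ has norm $O(J^{1-d/2})$ on $L^2(\mathbb R^d)$.

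**(T3) Sampling** [MSW, Corollary 2.1]. Suppose the multipliers $m_\lambda$ are supported in $(-\frac1{2s},\frac1{2s})^d$. Then the maximal operator of the multipliers $\sum_{\beta\in s^{-1}\mathbb Z^d}m_\lambda(\xi-\beta)$ has $\ell^2$ norm at most $C_d$ times the $L^2(\mathbb R^d)$ norm of the maximal operator of the $m_\lambda$.

**(T4) Ionescu–Wainger** [IW]. For $\rho>0$ and large $N$ there is a set of integers $Y$, with $\{1,\dots,N\}\subset Y\subset[1,e^{N^\rho}]$, that has the following property. If $4\varepsilon\le e^{-N^{2\rho}}$ and $1<p<\infty$, the multiplier $\sum_{q\in Y}\sum_{(a,q)=1}\hat\phi((\theta-a/q)/\varepsilon)$ has norm $O_{p,\rho}((\log N)^{C_\rho})$ on $\ell^p(\mathbb Z)$.

**(T5) Lattice points** ([HZ, Lemma 4]; see [HY, Lemma 2.1]). For $k\ge1$, any $k$-dimensional sphere of radius $O(\Lambda)$ in $\mathbb R^d$ contains $O(\Lambda^{k-1+\epsilon})$ lattice points.

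### A single scale

**Lemma 2.1** (Vinogradov). *Given $\theta$ and an integer $X\ge1$, there is an integer $s\ge1$ such that for all $\varepsilon>0$,*
$$\#\{1\le q\le X:\|q\theta\|\le\varepsilon\}\lesssim\varepsilon X+\min(X/s,\ \varepsilon/\|s\theta\|).$$

*Proof.* Choose a reduced fraction $a/s$ with $s\le2X$ and $|\theta-a/s|\le1/(2Xs)$. If $s\nmid q$, then $\|q\theta\|\ge\|qa/s\|/2$, which allows at most $4\varepsilon s(X/s+1)$ values of $q$. If $q=ks$, then $\|q\theta\|=k\|s\theta\|$. ∎

Put $K_t(v)=e(t|v|^2)e^{-2\pi|v|^2/\Lambda^2}$. Then
$$1_{|v|^2=n}=e^{2\pi n/\Lambda^2}\int_0^1e(-nt)K_t(v)\,dt.\tag{1}$$
For each $t$ choose a reduced fraction $a/q$ with $q\le\Lambda$ and $|t-a/q|\le1/(q\Lambda)$. Let $I_{Q,J}$ be the set of $t$ for which $Q\le q<2Q$ and $J\le1+\Lambda^2|t-a/q|<2J$. Then
$$A_\Lambda^*f\lesssim\sum_{QJ\le2\Lambda}U_{Q,J}f,\qquad U_{Q,J}f=\Lambda^{2-d}\int_{I_{Q,J}}|K_t*f|\,dt.$$

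**Lemma 2.2.** *We have $\|U_{Q,J}f\|_1\lesssim Q^2J\|f\|_1$ and $\|U_{Q,J}f\|_2\lesssim Q^{2-d/2}J^{1-d/2}\|f\|_2$. If $\hat f$ vanishes on $\mathfrak M(N)^d$, then*
$$\|U_{Q,J}f\|_2\lesssim Q^{2-d/2}J^{(3-d)/2}(Q/\Lambda+1/N)^{1/2}\|f\|_2.\tag{2}$$

*Proof.* The first bound follows from $|I_{Q,J}|\lesssim Q^2J\Lambda^{-2}$ and $\|K_t\|_1\lesssim\Lambda^d$. With $\zeta=\Lambda^{-2}-\mathrm i(t-a/q)$, Poisson summation gives
$$\hat K_t(\xi)=(2\zeta)^{-d/2}\sum_\beta G(a/q,\beta)e^{-\pi|\xi-\beta|^2/(2\zeta)}.$$
So on $I_{Q,J}$,
$$|\hat K_t(\xi)|\lesssim\Big(\frac{\Lambda^2}{QJ}\Big)^{d/2}w_q(\xi),\qquad w_q(\xi)=\prod_{i\le d}\exp\Big(-\delta\frac{\Lambda^2\|q\xi_i\|^2}{Q^2J^2}\Big).\tag{3}$$
Therefore
$$\|U_{Q,J}f\|_2\lesssim(QJ)^{1-d/2}\sum_{q}\|w_q\hat f\|_2\le Q^{2-d/2}J^{1-d/2}\Big(\int|\hat f|^2\frac1Q\sum_qw_q^2\Big)^{1/2},$$
where $Q\le q<2Q$. This gives the second bound. If $\xi_i\notin\mathfrak M(N)$ and $k\ge1$, Lemma 2.1 shows that $\|q\xi_i\|\le kQJ/\Lambda$ for only $O(kQJ(Q/\Lambda+1/N))$ of these $q$. Summing over $k$ against the Gaussian decay gives (2). ∎

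### The main term

Put $\bar c_k=\hat c_{n,k}(0)$. Define functions $\kappa_{n,s}$, multiplicatively in $s$, by
$$\kappa_{n,\ell}=c_{n,\ell}-\bar c_\ell,\qquad\kappa_{n,\ell^a}=c_{n,\ell^a}\quad(a\ge2).$$
Then $c_{n,q}=\sum\bar c_k\kappa_{n,s}$, where the sum runs over $q=sk$ with $k$ squarefree and $(s,k)=1$. Also $\hat\kappa_{n,s}=1_{\mathcal B_s}\hat c_{n,s}$. Here $\mathcal B_s$ consists of the $\beta$ whose order in $\mathbb T^d$ divides $s$ and is divisible by every prime $\ell$ with $\ell\,\|\,s$.

The numbers $b_{n,s}=\gamma_n\prod_{\ell\nmid s}(1+\bar c_\ell)$ are uniformly bounded. For $d\ge5$ this follows from $|\bar c_\ell|\lesssim\ell^{-3/2}$. For $d=4$ it follows from $|\bar c_\ell|\le\ell^{-2}(\ell,n)$ and $r_4(n)=8\sum_{e\mid n}e$.

Fix a small $c\in(0,1/10]$, and let $R\asymp\Lambda^c$ be a power of 2. For $n\sim\Lambda^2$, let $M_n$ be convolution with
$$\sum_{s<R}b_{n,s}\kappa_{n,s}(y)\,(\sigma_\lambda*\phi_{\lambda/R})(y).$$
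Let $\mu_{n,W}$ be the uniform probability measure on $\{v\bmod W:|v|^2\equiv n\}$.

**Lemma 2.3.** *We have $\|\hat A_n-\hat M_n\|_\infty\lesssim R^{-1/3}$. If $W\le R$, $(W,2n)=1$ and $\beta\in W^{-1}\mathbb Z^d$, then $\hat A_n(\beta)=\hat\mu_{n,W}(\beta)+O(R^{-1/3})$.*

*Proof.* In (T1), discard the terms with $q\ge R$ and replace the cutoff by $\hat\phi(\lambda(\xi-\beta)/R)$. Where the two cutoffs differ, $|\hat\sigma_\lambda|\lesssim R^{-3/2}$. Hence
$$\hat A_n(\xi)=\gamma_n\sum_{q<R}\sum_\beta\hat c_{n,q}(\beta)\,(\sigma_\lambda*\phi_{\lambda/R})^\wedge(\xi-\beta)+O(R^{-1/3}).$$
Expand $c_{n,q}$ and add the terms with $s<R\le sk$. This produces $\hat M_n$. The added terms total $O(R^{-1/3})$, because $|\bar c_k\hat\kappa_{n,s}|\le\sup|\hat c_{n,sk}|$.

At $\xi=\beta\in W^{-1}\mathbb Z^d$, the displayed formula gives $\hat A_n(\beta)=\gamma_n\sum_q\hat c_{n,q}(\beta)+O(R^{-1/3})$. The series is an Euler product. Its factor at $\ell$ is the limit as $a\to\infty$ of the mean of $\ell^a1_{|y|^2\equiv n\ (\ell^a)}e(-\beta_\ell\cdot y)$, where $\beta_\ell$ is the $\ell$-part of $\beta$. By Hensel's lemma the series equals $\hat\mu_{n,W}(\beta)\sum_q\hat c_{n,q}(0)$. Now use $\hat A_n(0)=1$. ∎

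Write $M_n=\sum_{S,J}M_n^{S,J}$. Here $M_n^{S,J}$ has kernel $\sum_{S\le s<2S}b_{n,s}\kappa_{n,s}\sigma_\lambda^J$ if $S<R$ and $J\le R$, and is zero otherwise. Let $M_*^{S,J}$ be the corresponding maximal operator over all $n$.

**Lemma 2.4.** *Let $p_0>1$, and let $c$ be small in terms of $p_0$. Then*
$$\|M^{S,J}_*f\|_2\lesssim(SJ)^{(3-d)/2+\epsilon}\|f\|_2,\qquad|M_n^{S,J}f(x)|\lesssim(SJ)^{1+\epsilon}\sup_{\rho\ge\lambda}\langle f\rangle_{B(x,\rho),p_0}.$$
*Consequently, if $\frac{d-1}{d-2}<p\le2$ and $c$ is small in terms of $p$, then*
$$\|M_*^{S,J}f\|_p\lesssim(SJ)^{-\delta}\|f\|_p.\tag{4}$$

*Proof.* Let $P_s$ be the Fourier projection to the $1/(10S^2)$-neighbourhood of $\mathcal B_s$. Expand $\hat\kappa_{n,s}$ in Gauss sums. For each $a$, the Gauss sum factor does not depend on $n$, so it can be applied to $P_sf$ first. Then (T2) and (T3) give
$$\|M_*^{S,J}f\|_2\lesssim(SJ)^{1-d/2}\sum_{S\le s<2S}\|P_sf\|_2.$$
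Write $s=s_1s_2$ with $s_1$ squarefree, $s_2$ squarefull and $(s_1,s_2)=1$. For fixed $s_2$ the projections $P_s$ are mutually orthogonal. The last sum is therefore at most $\sum_{s_2<2S}(2S/s_2)^{1/2}\|f\|_2\lesssim S^{1/2+\epsilon}\|f\|_2$.

For the pointwise bound, note that $|\kappa_{n,s}(y)|\lesssim s^\epsilon(s,|y|^2-n)$. So $\sum_{s<2S}|\kappa_{n,s}(y)|\lesssim S^{1+\epsilon}D(y)$, where $D(y)$ counts the positive integers below $2S$ that divide $|y|^2-n$. The density of the $y$ for which $m$ divides $|y|^2-n$ is $m^{-1}\sum_{q\mid m}\bar c_q\lesssim m^{-1+\epsilon}$.

Fix an integer $j\ge p_0'$ and take $c\le1/(2j)$. Expand $D^j$ and group the terms by least common multiple. On any ball of radius at least $\lambda$, the mean of $D^j$ is then $\lesssim\sum_{m\le(2S)^j}m^{-1+\epsilon}\lesssim S^{j\epsilon}$. Hölder's inequality and (T2) give the pointwise bound.

By the Hardy–Littlewood theorem, $M_*^{S,J}$ has norm $O((SJ)^{1+\epsilon})$ on $\ell^{p_1}$ for every $p_1>p_0$. Taking $p_0$ and $p_1$ close to 1 and interpolating with $\ell^2$ gives (4). ∎

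### Projection to the major arcs

Let $\{1,\dots,N\}\subset Y\subset[1,N_1]$ with $N_1\le\Lambda^{1/4}$. Let $\Pi_i$ have multiplier
$$\sum_{q\in Y}\sum_{(a,q)=1}\hat\phi(\Lambda(\xi_i-a/q)/N).$$
This multiplier is even, takes values in $[0,1]$, and equals 1 when $\xi_i\in\mathfrak M(N)$. Put $\Pi=\Pi_1\cdots\Pi_d$.

Suppose a family of kernels $K$ satisfies $|\hat K|\le a$ and $|K(y)|\lesssim_D(1+|y|/\Lambda)^{-D}$ for all $D$. Then
$$\big\|\sup_K|\Pi K|\big\|_1\lesssim\Lambda^\epsilon N_1^{3d}a+\Lambda^{-d}.\tag{5}$$
Indeed, the multiplier of $\Pi$ is supported on a set of measure $O(N_1^{3d}\Lambda^{-d})$, which bounds $\Pi K$ pointwise. Outside $|y|\le\Lambda^{1+\epsilon/d}$, the function $\Pi K$ is negligible by rapid decay.

Unless stated otherwise, **$N=\lfloor L^B\rfloor$ for a large constant $B$, and $Y$ is given by (T4) with $\rho=1/(4B)$.** Then $N_1=\Lambda^{o(1)}$, and each $\Pi_i$ has norm $L^{o(1)}$ on $\ell^p$ for every fixed $1<p<\infty$.

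**Proposition 2.5.**

(a) *If $\frac{d-1}{d-2}<p\le2$ and $B$ is large, then $\|\sup_{n\sim\Lambda^2}|(A_n\Pi-M_n)f|\|_p\lesssim L^{-2}\|f\|_p$. Hence $\sup_n|A_n\Pi f|$ is bounded on $\ell^p$, where $\Pi$ is taken at the scale of $n$.*

(b) *If $d=4$, then $\|A_\Lambda^*f\|_2\lesssim L\|f\|_2$ and $\|A_\Lambda^*(1-\Pi)f\|_2\lesssim\|f\|_2$.*

(c) *If $d\ge5$, then $\|\sup_{n\sim\Lambda^2}|(A_n-M_n)f|\|_2\lesssim\Lambda^{-\delta}\|f\|_2$.*

*Proof.* (a) Write $A_n\Pi-M_n=(A_n-M_n)\Pi-M_n(1-\Pi)$. The first term has maximal norm $O(\Lambda^{-\delta})$, by Lemma 2.3 and (5). For the second, $M_n^{S,J}(1-\Pi)=0$ when $4SJ\le N$. By (4), the remaining pieces contribute $N^{-\delta}L^{o(1)}$. The last assertion follows by summing over dyadic $\Lambda$ and using (4).

(b) Sum the bounds of Lemma 2.2, with $B\ge2$.

(c) Use $Y=\{1,\dots,N\}$ with $N=\lfloor R^{1/(20d)}\rfloor$. The argument for (a) now bounds $A_n\Pi-M_n$ by $O(\Lambda^{-\delta})$ on $\ell^2$. By (2), the term $A_n(1-\Pi)$ contributes $O(L\Lambda^{-1/2}+N^{-1/2})$. ∎

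## 3. An inverse theorem for points on a circle

Identify $\mathbb Z^2$ with $\mathbb Z[\mathrm i]$. In this section:

- $X\lessapprox Y$ means $X\le L^CY$. The constants in a conclusion may depend on those in the hypothesis.
- A frequency in $\mathbb T^2$ is *major* if it lies in $\mathfrak M(L^C)^2$.
- A *test function* is bounded by 1 and supported in $|y|\lesssim\Lambda$.
- $\int f$ means $\Lambda^{-2}\sum f$.

Fix $\eta\in(0,1/100)$ and integers $t\ge1$, $m\ge2$. Let $z_1,\dots,z_t$ be independent random Gaussian integers, with $z_j$ uniform on $Z_j\le|z_j|<2Z_j$, where
$$\exp(L^\eta/3)\le Z_j\le\exp(L^{1-\eta/2}).$$
Let $P_1,\dots,P_m$ be distinct monomials, each obtained from $z_1\cdots z_t$ by conjugating some of the variables. Given $z$, let $w$ be uniform on the Gaussian integers with $|wz_1\cdots z_t|\le2\Lambda$. Put
$$\mathcal L_z(f_1,\dots,f_m)=\int_x\mathbb E_w\prod_{i\le m}f_i(x+wP_i(z)).$$
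The points $x+wP_i(z)$ all lie on one circle centred at $x$.

**Theorem 3.1.** *If the $f_i$ are test functions and $\mathbb E_z|\mathcal L_z(f_1,\dots,f_m)|\gtrapprox1$, then $|\hat f_1(\xi)|\gtrapprox\Lambda^2$ for some major $\xi$.*

The proof adapts the concatenation method of [TZ, KKL] and the degree lowering method of Peluse and Prendiville [PP].

### Preliminaries

Call $P_i-P_j$, for $i\ne j$, a *difference*. For $D\in\mathbb Z[\mathrm i]$, let $\nu_{D,\rho}$ be the uniform probability measure on the multiples of $D$ of modulus at most $\rho\Lambda$.

**Lemma 3.2.** *Let $D,D'$ be differences, and let $z'$ be an independent copy of $z$. For each $A$, outside an event of probability $L^{-A}$,*
$$|D(z)|\gtrapprox|P_1(z)|,\qquad|D'(z')|\gtrapprox|P_1(z')|,\qquad|\gcd(D(z),D'(z'))|\lessapprox1.$$
*In that case $\nu_{D(z),\rho}*\nu_{D'(z'),\rho'}\lessapprox\Lambda^{-2}$ pointwise whenever $\rho,\rho'\gtrapprox1$.*

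*Proof.* Write $D=U(V-\bar V)$, where $V$ is the product of the variables on which the two monomials differ. Fixing all variables except one in $V$ shows that $|V-\bar V|\le\varepsilon|V|$ has probability $O(\varepsilon+\max_jZ_j^{-1})$. This gives the first two bounds.

The polynomials $F=|D|^2$ and $F'=|D'|^2$ are fixed, nonzero and integral in $2t$ real variables. For such a polynomial, the density $\varrho(\ell^a)$ of zeros modulo $\ell^a$ satisfies the standard bound $\varrho(\ell^a)\lesssim\min(\ell^{-1},\ell^{-\delta a})$. Comparing with an Euler product gives $\sum_{q>T}\varrho(q)\varrho'(q)\lesssim T^{-\delta}$.

Let $T$ be a large power of $L$. If $\gcd(F(z),F'(z'))>T$, then the two values have a common divisor in $(T,T^2]$ or a common prime factor above $T$. The first event has probability $O(T^{-\delta})$, since $T^2\le Z_j$. For the second, a nonzero value $F'(z')$ has $O(L)$ prime factors. By the Schwartz–Zippel lemma, each one above $T$ divides $F(z)$ with probability $O(1/T)$. This proves the gcd bound.

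Finally, in a representation $y=a+a'$ with $D(z)\mid a$ and $D'(z')\mid a'$, the term $a$ is determined modulo the least common multiple, which has modulus $\Lambda^{o(1)}$. Counting these $a$ gives the convolution bound. ∎

Put $\Delta_hf(x)=f(x)\overline{f(x+h)}$, and iterate this for tuples $h=(h_1,\dots,h_k)$. Define
$$\|f\|_{U^k}^{2^k}=\Lambda^{-2k}\sum_h\int\Delta_hf,\qquad[f]_{\nu_1,\dots,\nu_k}=\mathbb E_h\int\Delta_hf.$$
In the second expression, $h_j$ is the difference of two independent samples from $\nu_j$.

We use the *box inequality*, which follows from $k$ applications of Cauchy–Schwarz. Suppose $h_1,\dots,h_k$ are independent, $|b_j|\le1$, and $b_j$ does not depend on $h_j$. Then
$$\Big|\mathbb E_hF(h)\prod_jb_j(h)\Big|^{2^k}\le\mathbb E_{h^0,h^1}\prod_{\omega\in\{0,1\}^k}\mathcal C^{|\omega|}F(h^\omega),\tag{6}$$
where $\mathcal C$ is conjugation and $h^\omega=(h_1^{\omega_1},\dots,h_k^{\omega_k})$.

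Here is the consequence we need. Let $\mu$ be a measure of mass $O(1)$ on a lattice, and let $\psi$ be a homomorphism from that lattice to $\mathbb Z^2$ with $\psi_*\mu\lesssim\Lambda^{-2}$. Let $v_1,\dots,v_k$ be independent random lattice vectors. Suppose that translation by $v_j$ preserves a function $F_j$ with $|F_j|\le1$, and changes $\mu$ by at most $\varepsilon$ in $\ell^1$. Then for a test function $f$,
$$\Big|\sum(f\circ\psi)F_1\cdots F_k\,\mu\Big|\lesssim\varepsilon+[f]_{\nu_1,\dots,\nu_k}^{1/2^k},\tag{7}$$
where $\nu_j$ is the law of $\psi(v_j)$. To see this, translate by $v_1+\dots+v_k$, apply (6) at each point, and use Hölder's inequality.

### Step 1: control by a Gowers norm

*Claim. Suppose all the functions are bounded by 1, $f_i$ is a test function, and $\mathbb E_z|\mathcal L_z|\gtrapprox1$. Then $\|f_i\|_{U^K}\gtrapprox1$ for some $K=K(m)\ge2$.*

For $j\ne i$, the shift $(x,w)\mapsto(x-aP_j,w+a)$ fixes the argument of $f_j$ and moves that of $f_i$ by $a(P_i-P_j)$. Take $a$ uniform subject to $|a(P_i-P_j)|\le\rho\Lambda$, where $\rho$ is a sufficiently high power of $1/L$. By Lemma 3.2 and (7), with $f=f_i$ and $k=m-1$,
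$$\mathbb E_z\big|[f]_{\nu_{D_1(z),\rho},\dots,\nu_{D_k(z),\rho}}\big|\gtrapprox1\tag{8}$$
for certain differences $D_j$.

We show by induction on $k$ that (8), for any test function $f$ and any $1\lessapprox\rho\le1$, implies that some Gowers norm of $f$, of order depending only on $k$, is $\gtrapprox1$. For $k=0$, (8) says that $\|f\|_{U^1}=|\int f|\gtrapprox1$.

For $k\ge1$ the bracket is nonnegative and equals $\int f\,\mathcal D_z$, where
$$\mathcal D_z(x)=\mathbb E_h\prod_{\omega\ne0}\mathcal C^{|\omega|}f(x+\omega\cdot h).$$
Cauchy–Schwarz gives $\mathbb E_{z,z'}|\int\mathcal D_z\overline{\mathcal D_{z'}}|\gtrapprox1$. For fixed $z,z'$, this integral is an average over $(x,h,h')$. We apply (7) with $\psi=x+h_k$ and the following shifts, where $\rho'/\rho$ is a sufficiently high power of $1/L$.

- For $j<k$, use $(x,h_j)\mapsto(x+a,h_j-a)$ with $a\sim\nu_{D_j(z),\rho'}$. This fixes every factor of $\mathcal D_z$ with $\omega_j=1$.
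- For $j\le k$, use $(x,h'_j,h_k)\mapsto(x+a',h_j'-a',h_k+a)$ with $a'\sim\nu_{D_j(z'),\rho'}$ and $a\sim\nu_{D_k(z),\rho'}$. This fixes every factor of $\mathcal D_{z'}$ with $\omega_j=1$.

Every factor except $\bar f(x+h_k)$ is fixed by one of these shifts. Shifts of the second kind move $\psi$ by $a+a'$. By Lemma 3.2, the law of $a+a'$ is $\lessapprox\Lambda^{-2}$ outside a negligible set of $(z,z')$. Therefore
$$\Lambda^{-2k}\sum_{l\in(\mathbb Z^2)^k}\mathbb E_z\big|[\Delta_lf]_{\nu_{D_1(z),\rho'},\dots,\nu_{D_{k-1}(z),\rho'}}\big|\gtrapprox1.$$
By induction, $\|\Delta_lf\|_{U^K}\gtrapprox1$ for $\gtrapprox\Lambda^{2k}$ values of $l$. Hence $\|f\|_{U^{K+k}}\gtrapprox1$.

### Step 2: characters

*Claim. If $\mathbb E_z|\mathbb E_we(\sum_i\xi_i\cdot wP_i(z))|\gtrapprox1$, then every $\xi_i$ is major.*

The phase $\Phi(w,z_1,\dots,z_t)$ is a real multilinear form. For $u_0\in\{1,\mathrm i\}$, summing geometric series gives $\|\Phi(u_0,z)\|\lessapprox Z_1\cdots Z_t/\Lambda$ with probability $\gtrapprox1$.

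Suppose that a multilinear form satisfies $\|\Phi'(z_j,\dots,z_t)\|\le\varepsilon\le\Lambda^{-1/2}$ with probability $\gtrapprox1$. Let $u\in\{1,\mathrm i\}$. For a proportion $\gtrapprox1$ of the tuples $(z_{j+1},\dots,z_t)$, this inequality holds at $\gtrapprox Z_j$ points $z_j$ on some line in direction $u$. Take differences along that line, apply Lemma 2.1, and pigeonhole. We obtain one $s\lessapprox1$ such that $\|s\Phi'(u,z_{j+1},\dots,z_t)\|\lessapprox\varepsilon/Z_j$ with probability $\gtrapprox1$.

Iterating, every coefficient $\Phi(u_0,\dots,u_t)$ with $u_j\in\{1,\mathrm i\}$ lies in $\mathfrak M(L^C)$. The map from $(\xi_1,\dots,\xi_m)\in\mathbb R^{2m}$ to these coefficients has an integer matrix. It is injective, because distinct monomials in $z,\bar z$ are linearly independent over $\mathbb C$. So it has a rational left inverse, and each $\xi_i$ is major.

### Step 3: degree lowering

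We prove the following statement by induction on $k$. The case $k=m$ is Theorem 3.1.

*$(\mathrm H_k)$ Let $f_1,\dots,f_k$ be test functions, and let $f_i(y)=e(\xi_i\cdot y)$ for $i>k$. If $\mathbb E_z|\mathcal L_z|\gtrapprox1$, then all these $\xi_i$ are major, and $|\hat f_1|\gtrapprox\Lambda^2$ at some major frequency.*

For $k=1$, put $\xi_1=-\sum_{i>1}\xi_i$. Then $|\mathcal L_z|=\Lambda^{-2}|\hat f_1(\xi_1)|\,|\mathbb E_we(\sum_i\xi_i\cdot wP_i)|$, and Step 2 applies.

Let $k\ge2$. Choose unimodular $c(z)$ with $c(z)\mathcal L_z=|\mathcal L_z|$, and put
$$F_{z,w}(y)=c(z)\prod_{i\ne k}f_i(y+w(P_i-P_k)),\qquad\mathcal D=\mathbb E_{z,w}F_{z,w}.$$
These are test functions, and $\int f_k\mathcal D\gtrapprox1$. So $\int|\mathcal D|^2\gtrapprox1$, which means that the hypothesis still holds with $f_k$ replaced by $\bar{\mathcal D}$. Step 1 gives $\|\mathcal D\|_{U^K}\gtrapprox1$.

Suppose $j=K-2\ge1$. We lower $K$ by one. Let $M$ be an integer that is a large constant multiple of $\Lambda$. By Parseval's identity on $(\mathbb Z/M)^2$, there are a set $\mathcal H$ of $\gtrapprox\Lambda^{2j}$ tuples $h$ and frequencies $\varphi(h)\in M^{-1}\mathbb Z^2/\mathbb Z^2$ such that
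$$\Big|\int_y\Delta_h\mathcal D(y)\,e(\varphi(h)\cdot y)\Big|\gtrapprox1\qquad(h\in\mathcal H).$$
Sum over $h\in\mathcal H$ with unimodular weights. Expand only the factor $\mathcal D(y+h_1+\dots+h_j)$ as an average over $z,w$. Every other factor of $\Delta_h\mathcal D$ omits some $h_i$. Apply (6) in $h$ for fixed $y,z,w$, then average and translate $y$. This gives
$$\sum_{\substack{h^0,h^1\\ h^\omega\in\mathcal H\ \forall\omega}}\Big|\mathbb E_{z,w}\int_y\Delta_{h^1-h^0}\mathcal C^jF_{z,w}(y)\,e(\partial\varphi\cdot y)\Big|\gtrapprox\Lambda^{4j},\qquad\partial\varphi=\sum_\omega(-1)^{|\omega|}\varphi(h^\omega).$$
Differencing turns the characters $f_i$ with $i>k$ into constants. So $(\mathrm H_{k-1})$ shows that $\partial\varphi$ is major for $\gtrapprox\Lambda^{4j}$ pairs $(h^0,h^1)$.

The grid $M^{-1}\mathbb Z^2/\mathbb Z^2$ contains only $\lessapprox1$ major points. By pigeonholing, we may fix both $h^1$ and the value of $\partial\varphi$. Then, for $\gtrapprox\Lambda^{2j}$ elements $h\in\mathcal H$, we have $\varphi(h)=\sum_{i\le j}\varphi_i(h)$, where $\varphi_i$ does not depend on $h_i$. Extend each $\varphi_i$ to all $h$ with the same property. By positivity,
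$$1\lessapprox\Lambda^{-2j}\sum_h\Big|\int_y\Delta_h\mathcal D(y)\,e\Big(\sum_i\varphi_i(h)\cdot y\Big)\Big|^2=\Lambda^{-2j-2}\sum_{l,h}\int_y\Delta_h\Delta_l\mathcal D(y)\prod_ie(-\varphi_i(h)\cdot l).$$
For fixed $y,l$, every factor except $\Delta_l\mathcal D(y+h_1+\dots+h_j)$ omits some $h_i$. So (6) gives $\|\mathcal D\|_{U^{j+1}}\gtrapprox1$, and $j+1=K-1$.

Repeating this, we reach $\|\mathcal D\|_{U^2}\gtrapprox1$. Hence $|\int_y\mathcal D(y)e(\xi_k\cdot y)|\gtrapprox1$ for some $\xi_k$. This says that the hypothesis holds with $f_k$ replaced by a character, and $(\mathrm H_{k-1})$ finishes the proof. ∎

We also need a form of the theorem that is effective for functions of small density. Call $h$ *$A'$-uniform* if $|\hat h|\le L^{-A'}\Lambda^2$ on $\mathfrak M(L^{A'})^2$.

**Corollary 3.3.** *Fix positive integers $e_2,\dots,e_m$ with sum at least 2. For every $A$ there is $A'$ such that every real $A'$-uniform test function $h$ satisfies*
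$$\mathbb E_z|\mathcal L_z(h,h^{e_2},\dots,h^{e_m})|\le L^{-A}\beta,\qquad\beta=\int h^2.$$

*Proof.* Put $\tau=L^{-A-1}$ and $F=\{|h|>\tau\}$. There are at least three factors $h$. So by Cauchy–Schwarz, the terms in which $x+wP_1$ or $x+wP_2$ lies outside $F$ contribute at most $2\tau\beta$.

The other terms contribute at most $\Lambda^{-2}|F|^{1/2}\|1_F*\mu\|_2$, where $\mu$ is the law of $w(P_1-P_2)$. Expanding the square and using Lemma 3.2 gives
$$\|1_F*\mu\|_2^2\le\tau^6|F|+L^C\Lambda^{-2}|F|^2.$$
Since $|F|\le\tau^{-2}\beta\Lambda^2$, these terms contribute at most $2\tau\beta$ when $\beta\le L^{-C}\tau^8$. For larger $\beta$, apply Theorem 3.1. ∎

## 4. Proof of Theorem A

In this section $d=4$. Let $\mathcal P$ be the set of primes $\ell\equiv1\pmod4$ with $\exp(L^\eta)\le\ell\le\exp(L^{1-\eta})$. By Mertens' theorem,
$$\sum_{\ell\in\mathcal P}2/\ell=(1-2\eta)\log L+O(1).$$
Put
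$$k(u)=\min\big(\#\{\ell\in\mathcal P:\ell\,\|\,u\},\lfloor\log L\rfloor\big),\qquad k(0)=0,\qquad\theta_0=1-2^{-1/2}.$$

**Lemma 4.1 (few circles are biased).** *For every $A$ there is $A'$ with the following property. If $h$ is a real $A'$-uniform test function, then there are at most $L^{-A}\Lambda^2\|h\|_2^2$ pairs $(a,u)$, with $a\in\mathbb Z^2$ and $0\le u<4\Lambda^2$, such that*
$$\Big|\sum_{|v|^2=u}h(a+v)\Big|>L^\eta2^{-k(u)/2}r_2(u).$$

*Proof.* Let $N_k$ count these pairs with $k(u)=k$. Then $N_0=0$, so let $k\ge1$. Fix a Gaussian prime above each $\ell\in\mathcal P$. Given distinct $\ell_1,\dots,\ell_k$ with Gaussian primes $\pi_1,\dots,\pi_k$, and given $\omega\in\{0,1\}^k$, put $\pi^\omega=\prod_j\mathcal C^{\omega_j}\pi_j$.

If each $\ell_j\,\|\,u$, then the circle $|v|^2=u$ is a disjoint union of blocks $\{w\pi^\omega:\omega\in\{0,1\}^k\}$. A biased circle therefore contains a block with $|\mathbb E_\omega h(a+w\pi^\omega)|>L^\eta2^{-k/2}$. For even $s\ge4$, Markov's inequality gives
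$$N_kL^{\eta s}2^{-ks/2}\lesssim\frac{\Lambda^4}{k!}\sum_{\ell_1,\dots,\ell_k}\frac1{\ell_1\cdots\ell_k}\,\mathbb E_{\omega^1,\dots,\omega^s}\Big|\int_a\mathbb E_w\prod_{i\le s}h(a+w\pi^{\omega^i})\Big|,$$
where $w$ is uniform on $|w\pi_1\cdots\pi_k|\le2\Lambda$. Put $\beta=\int h^2$.

The tuples $(\omega^i)$ in which every entry is repeated have probability $O_s(2^{-ks/2})$. For them we bound the absolute value by $\beta$. Their contribution is $O(\Lambda^4L\,2^{-ks/2}\beta)$, because $(\sum_{\mathcal P}1/\ell)^k/k!\le L$.

Now fix a tuple in which some entry occurs exactly once. Group the indices $j\le k$ by the pattern $(\omega^1_j,\dots,\omega^s_j)$. This gives $t\le2^s$ nonempty groups. Let $z_1,\dots,z_t$ be the products of the $\pi_j$ over these groups. Distinct $\omega^i$ give distinct monomials in $z,\bar z$. So the absolute value has the form $|\mathcal L_z(h,h^{e_2},\dots,h^{e_m})|$.

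Each $z$ comes from at most $k!$ tuples of primes. The contribution of our fixed tuple is thus at most $\Lambda^4\sum_z|z_1\cdots z_t|^{-2}|\mathcal L_z|$. This sum splits into $O(L^t)$ dyadic ranges, all of the size allowed in Section 3. By Corollary 3.3 it is $O(L^{-A_1}\beta)$ for any prescribed $A_1$, provided $A'$ is large.

Since $2^{ks/2}\le L^s$, we get $N_k\lesssim\Lambda^4\beta(L^{1-\eta s}+L^{s-A_1})$. Choose $s$ large, then $A_1$ large, and sum over $k\le\log L$. ∎

**Lemma 4.2 (most points lie on rich circles).** *Let $n\sim\Lambda^2$, and let $v$ be uniform on the sphere $|v|^2=n$ in $\mathbb Z^4$. With $u=v_1^2+v_2^2$, we have $\mathbb E\,2^{-k(u)/2}\lesssim L^{-\theta_0(1-2\eta)}$.*

*Proof.* Remove from $\mathcal P$ the $O(L)$ primes dividing $n$. This changes $\sum1/\ell$ by $o(1)$. With $X_\ell=1_{\ell\|u}$,
$$2^{-k(u)/2}\le2L^{-1/3}+\prod_\ell(1-\theta_0X_\ell).$$
Let $E_i$ be the $i$-th elementary symmetric function of the $\theta_0X_\ell$, and let $j=2\lceil5\log L\rceil$. By Bonferroni's inequalities,
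$$0\le\sum_{i\le j}(-1)^iE_i-\prod_\ell(1-\theta_0X_\ell)\le E_{j+1}.$$
The truncated sum has $\Lambda^{o(1)}$ monomials, each periodic in $v$ with period $\Lambda^{o(1)}$. By Lemma 2.3, we may compute its mean, with error $O(\Lambda^{-\delta})$, as if the residues $v\bmod\ell^2$ were independent with laws $\mu_{n,\ell^2}$.

In that model, $\mathbb EX_\ell=2/\ell+O(\ell^{-2})$. This is a direct count, since $v_1^2+v_2^2$ is equivalent to the form $xy$ modulo $\ell^2$. So the product has mean $O(L^{-\theta_0(1-2\eta)})$, and $\mathbb EE_{j+1}\le(\log L)^{j+1}/(j+1)!\le L^{-1}$. ∎

For $a,y'\in\mathbb Z^2$ and $u\ge0$, the *circle* $(a,y',u)$ is $\{(y,y'):|y-a|^2=u\}$. The sphere with centre $(a,b)$ and squared radius $n$ is the disjoint union of the circles $(a,y',n-|y'-b|^2)$. The next lemma is a version of Córdoba's $L^2$ argument.

**Lemma 4.3 (from circles to spheres).** *Let $\mathscr C$ be a finite set of circles. Let $G$ be the set of centres of spheres with $n\sim\Lambda^2$ that contain at least $\tau\Lambda^2$ circles of $\mathscr C$. Then $|G|\lesssim L\tau^{-2}\Lambda^{-2}|\mathscr C|$.*

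*Proof.* Fix $a$, and let $G_a$ and $\mathscr C_a$ be the corresponding slices. Choose one such sphere for each $b\in G_a$. Let $m(C)$ be the number of chosen spheres that contain the circle $C$.

If the spheres at $b\ne b'$ share a circle, then $|b-b'|<4\Lambda$. The values $y'$ of their common circles lie on one line perpendicular to $b-b'$. So there are $O(\Lambda/|z|)$ common circles, where $z$ is the primitive vector in the direction of $b-b'$. Each $z$ arises from $O(\Lambda/|z|)$ differences. Hence
$$\sum_Cm(C)^2\lesssim|G_a|\Big(\Lambda^2+\sum_{0<|z|<4\Lambda}\frac{\Lambda^2}{|z|^2}\Big)\lesssim L\Lambda^2|G_a|.$$
Cauchy–Schwarz gives $\tau\Lambda^2|G_a|\lesssim(|\mathscr C_a|\,L\Lambda^2|G_a|)^{1/2}$. Rearrange and sum over $a$. ∎

**Proposition 4.4.** *Let $0<\theta<\theta_0$ and let $B$ be large. For every finite $F\subset\mathbb Z^4$,*
$$|\{A_\Lambda^*(1-\Pi)1_F>L^{-\theta}\}|\lesssim L^{-2}|F|.$$

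*Proof.* Choose $\eta$ with $3\eta<\theta_0-\theta$. We have $1-\Pi=\sum_i(1-\Pi_i)\prod_{j<i}\Pi_j$. By symmetry, it suffices to treat, at level $L^{-\theta}/4$, a real function $f$ with two properties:

- $\hat f(\xi)=0$ whenever $\xi_1\in\mathfrak M(N)$;
- $\|f\|_p^p\lesssim_pL|F|$ for every $1<p<\infty$.

Write $f=f_0+f_1$ with $f_1=f1_{|f|>L^\eta}$. Taking $p$ large gives $\|f_1\|_1+\|f_1\|_2^2\lesssim_DL^{-D}|F|$ for every $D$. So $f_1$ is handled by the first bound in Proposition 2.5(b).

Let $\mathscr C$ be the set of circles $(a,y',u)$ with $u<4\Lambda^2$ on which the sum of $f_0$ has modulus greater than $L^{2\eta}2^{-k(u)/2}r_2(u)$. We claim that
$$|\mathscr C|\lesssim L^{-21}\Lambda^2|F|.\tag{9}$$

Tile $\mathbb Z^2$ by squares $E$ of side $\Lambda$. Let $\chi_E$ be a smooth bump at scale $\Lambda$ with $1_{5E}\le\chi_E\le1_{7E}$. The function $h_{E,y'}=L^{-\eta}\chi_Ef_0(\cdot,y')$ is a translate of a test function. Take $A'$ from Lemma 4.1 with $A=22$. The pairs $(E,y')$ for which $h_{E,y'}$ is $A'$-uniform then contribute $O(L^{-22}\Lambda^2\|f\|_2^2)$ circles with $a\in E$, which is acceptable.

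It remains to count the other pairs. Let $B\ge2A'+23$ and $\xi\in\mathfrak M(L^{A'})^2$. The Fourier transform of $f(\cdot,y')$ vanishes within distance $2\sqrt N/\Lambda$ of $\xi$. So the Fourier transform of $(\chi_E*\phi_{\Lambda/\sqrt N})f(\cdot,y')$ vanishes at $\xi$. Also
$$|\chi_E-\chi_E*\phi_{\Lambda/\sqrt N}|\lesssim N^{-1/2}w_E,\qquad w_E(y)=(1+\operatorname{dist}(y,E)/\Lambda)^{-3}.$$
A non-uniform pair therefore satisfies
$$L^{-A'}\Lambda^2\lesssim N^{-1/2}\Lambda\Big(\sum_y|f(y,y')|^2w_E(y)\Big)^{1/2}+\sum_{y\in7E}|f_1(y,y')|.$$
The number of such pairs is
$$\lesssim\Lambda^{-2}\big(L^{2A'}N^{-1}\|f\|_2^2+L^{A'}\|f_1\|_1\big)\lesssim L^{-21}\Lambda^{-2}|F|.$$
Each accounts for at most $4\Lambda^4$ circles. This proves (9).

Apply Lemma 4.3 with $\tau=L^{-9}$. Outside a set of $O(L^{-2}|F|)$ centres $x$, every sphere with $n\sim\Lambda^2$ contains fewer than $L^{-9}\Lambda^2$ circles of $\mathscr C$. By Hölder's inequality and the third moment of the divisor function,
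$$\sum_ur_2(u)^2r_2(n-u)\le\sum_{u\le n}r_2(u)^3\lesssim L^7\Lambda^2.$$
So by Cauchy–Schwarz, those circles carry $O(L^{-1}\Lambda^2)$ lattice points. On the remaining circles, use the definition of $\mathscr C$ and Lemma 4.2. We get
$$|A_nf_0(x)|\lesssim L^{\eta-1}+L^{2\eta-\theta_0(1-2\eta)}=o(L^{-\theta}).\qquad∎$$

*Proof of Theorem A.* Let $0<\alpha\le1$ and write $A_n=A_n\Pi+A_n(1-\Pi)$. We estimate $|\{A_*1_F>\alpha\}|$.

By Proposition 2.5(a) with $p=2$, the first term contributes $O(\alpha^{-2}|F|)$. For the second term, there are $O(\alpha^{-1/\theta})$ dyadic scales with $L^{-\theta}>\alpha/2$. Each contributes $O(\alpha^{-2}|F|)$ by Proposition 2.5(b). By Proposition 4.4, all the other scales together contribute $O(\sum_\Lambda L^{-2}|F|)=O(|F|)$. Thus
$$|\{A_*1_F>\alpha\}|\lesssim\alpha^{-2-1/\theta}|F|.$$
Interpolate with the trivial $\ell^\infty$ bound, and note that $2+1/\theta_0=4+\sqrt2$. ∎

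*Proof of the Corollary.* Calderón's transference principle carries Theorem A, Proposition 4.4, Proposition 2.5(a) and (4) over to the action. By the maximal inequality and density, it suffices to treat $f=1_F$. Put $g=f-\int f$. Then
$$A_ng=A_n(1-\Pi)f+(A_n\Pi-M_n)g+\sum_{S,J}M_n^{S,J}g.$$
The first term tends to zero almost everywhere by Proposition 4.4 and Borel–Cantelli. So does the second, because its dyadic maximal functions have summable $L^2$ norms.

For fixed $S,J$, the kernel of $M_n^{S,J}$ is a bounded function of fixed period times a dilate of a fixed radial Schwartz function. Wiener's ergodic theorem for the period lattice gives $M_n^{S,J}g\to0$ almost everywhere. Finally, (4) controls the tail of the sum over $S,J$. ∎

## 5. Proofs of Theorems C and D

*Proof of Theorem C.* Let $\frac{d-1}{d-2}<p_1<p\le2$. By (4), $\sup_n|M_nf|$ is bounded on $\ell^{p_1}$ and on $\ell^p$. So $A_n-M_n$ has norm $O(1)$ on $\ell^{p_1}$. By Lemma 2.3 it has norm $O(n^{-\delta})$ on $\ell^2$. Interpolation gives norm $O(n^{-\delta})$ on $\ell^p$, and this is summable along a lacunary sequence. Larger $p$ follow by interpolation with $\ell^\infty$.

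For the converse it suffices, again by interpolation, to treat $p=\frac{d-1}{d-2}$. Like Zienkiewicz, we test on periodic functions, but we use many primes at once.

The sequence $n_k=2(k!+k)+1$, $k\ge3$, is lacunary and odd. It visits each residue class modulo any odd $W$ infinitely often. Suppose its maximal operator is bounded on $\ell^p$. Truncating periodic functions to large cubes and using Lemma 2.3, we find that
$$\Big\|\max_{(b,W)=1}\mu_{b,W}*f\Big\|_{L^p}\le C\|f\|_{L^p}$$
for all $f\ge0$ on the probability space $(\mathbb Z/W)^d$, with $C$ independent of $W$.

Let $W$ be a product of distinct large primes. Take $f=\prod_{\ell\mid W}f_\ell$, where $f_\ell=1+\varepsilon\ell^{d-2}1_{y\equiv0\ (\ell)}$. By the Chinese remainder theorem, both sides factor over $\ell$. The function
$$\max_{b\ne0}\mu_{b,\ell}*f_\ell=1+\varepsilon\ell^{d-2}\sum_{b\ne0}\mu_{b,\ell}$$
has mean $1+\varepsilon(\ell-1)/\ell^2\ge1+\varepsilon/(2\ell)$. On the other hand, $(d-2)p=d-1$, so $\|f_\ell\|_{L^p}\le1+4\varepsilon^p/\ell$ for large $\ell$.

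Fix $\varepsilon$ with $4\varepsilon^p<\varepsilon/4$. Each prime then contributes a ratio of at least $1+\delta/\ell$. The product of these ratios is unbounded, a contradiction. ∎

*Proof of Theorem D.* Let $p=d/(d-2)$, which lies in $(\frac{d-1}{d-2},2)$. By Proposition 2.5(a), it suffices to bound
$$\sup_\Lambda\sum_{Q,J}V^\Lambda_{Q,J}f,\qquad V^\Lambda_{Q,J}=U_{Q,J}(1-\Pi).$$
Interpolating between $\ell^1$ and $\ell^2$ to reach $\ell^p$ uses the weights $\frac{d-4}d$ and $\frac4d$. With these weights, the bounds $Q^2J$ and $Q^{2-d/2}J^{(3-d)/2}$ combine to $J^{(2-d)/d}$.

*The terms with $Q\le\Lambda/N$.* First interpolate these two bounds for $U_{Q,J}$ to some $p_1\in(1,p)$, where $1-\Pi$ has norm $L^{o(1)}$. Then interpolate with (2). This gives
$$\|V^\Lambda_{Q,J}\|_{p\to p}\lesssim L^{o(1)}N^{-\delta}J^{(2-d)/d},$$
with $\delta$ independent of $B$. For large $B$ this is summable over $Q$, $J$ and $\Lambda$.

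*The terms with $Q=2^{-k}\Lambda>\Lambda/N$.* Fix $k$ and $J$, and write $V^\Lambda$ for the operator. By (3) and (5), $\|\Pi K_t\|_1\lesssim\Lambda^d$ on $I_{Q,J}$. Hence
$$\|V^\Lambda\|_{1\to1}\lesssim a\Lambda^2,\qquad\|V^\Lambda\|_{2\to2}\lesssim b\Lambda^{2-d/2},$$
where $a=4^{-k}J$ and $b=2^{k(d-5)/2}J^{(3-d)/2}$. At scale $\Lambda$, split $f$ at height $h\Lambda^{d-2}$. A union bound over $\Lambda$ gives
$$|\{\sup_\Lambda V^\Lambda f>\alpha\}|\lesssim\sum_y\Big(\frac{a|f(y)|}\alpha\sum_{h\Lambda^{d-2}<|f(y)|}\Lambda^2+\frac{b^2|f(y)|^2}{\alpha^2}\sum_{h\Lambda^{d-2}\ge|f(y)|}\Lambda^{4-d}\Big).$$
The right side is $\lesssim(a\alpha^{-1}h^{1-p}+b^2\alpha^{-2}h^{2-p})\|f\|_p^p$. Taking $h=a\alpha/b^2$ gives the weak type norm
$$O(a^{(d-4)/d}b^{4/d})=O(2^{-2k/d}J^{(2-d)/d}).$$
Since $\ell^{p,\infty}$ is normable, we may sum over $k\ge0$ and $J$. ∎

## 6. Proof of Theorem B

Let $d\ge5$. Put $p_d=d/(d-2)$ and $\tau_d=\nu p_d$, so that $d/2<\tau_d<d-1$.

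### An incidence bound

**Proposition 6.1.** *Let $F$ and $G$ lie in a cube of side $O(\Lambda)$. Suppose each $x\in G$ is the centre of a sphere with $n(x)\sim\Lambda^2$ that contains at least $r\ge1$ points of $F$. Put $K=|F|/r$. Then*
$$|G|\lesssim\Lambda^\epsilon T,\qquad T=\Lambda^dK^\nu r^{-2\nu/(d-2)}.$$

*Proof.* We may assume $K\ge1$ and $4\le r\le\Lambda^{d-2}$, since bounded $r$ is trivial and $r$ may be decreased by a constant factor. Fix a small $\eta>0$. In this proof $\lessapprox$ allows a factor $\Lambda^{O(\eta)}$. Since $2\nu\ge d-2$,
$$T\ge\Lambda^{2d-2}(K/\Lambda^2)^\nu r^{-1}.\tag{10}$$
If $K\ge\Lambda^{2-2\eta}$, then $T\gtrapprox\Lambda^d$ and we are done.

*Case 1: $\Lambda^{1-\eta}\le K<\Lambda^{2-2\eta}$.* We use the absorption idea of [KLM1]. Put $X=\Lambda^{2-2\eta}/K\le\Lambda^{1-\eta}$ and
$$\chi(t)=\sum_{q\le X}\sum_{(a,q)=1}\hat\phi(q\Lambda^2(t-a/q)/X).$$
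These bumps are disjoint, and $\chi=1$ on $I_{Q,J}$ when $4QJ\le X$. The $m$-th Fourier coefficient of $\chi$ is $O(X\Lambda^{-2}\sum_{q\le X}(q,m)/q)$. This is $o(1)$ for $m=0$, and $O(X\Lambda^{-2+\epsilon})=o(1/K)$ for $0<|m|\lesssim\Lambda^2$.

Let $I\ge r|G|$ be the number of incidences between $F$ and the spheres. Insert $1=\chi+(1-\chi)$ in (1), and apply Lemma 2.2 to the second part. We get
$$I\le o(I)+o(|F||G|/K)+C\Lambda^{d-2}X^{2-d/2}(|F||G|)^{1/2}.$$
The first two terms can be absorbed into the left side. Hence $|G|\lessapprox\Lambda^{2d-2}(K/\Lambda^2)^{d-3}r^{-1}$, which is at most $T$ by (10).

*Case 2: $K<\Lambda^{1-\eta}$.* Some point of $F$, say the origin, lies on at least $|G|/K$ of the spheres. These spheres have equations $2x\cdot y=|y|^2$.

By averaging, choose a prime $\ell\asymp\Lambda$, larger than the side of the cube, that divides $|y|^2$ for only $O(L|F|/\Lambda)=o(r)$ points $y\in F\setminus\{0\}$. Discard these points and the origin. The remaining $y$ define distinct hyperplanes $\{x:2x\cdot y=|y|^2\}$ in $\mathbb F_\ell^d$.

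Distinct hyperplanes are independent or disjoint as events. So the number of them through a random point has mean and variance at most $|F|/\ell=o(r)$. Each of our centres lies on at least $r/2$ of them. Chebyshev's inequality gives $|G|/K\lesssim\Lambda^{d-1}|F|/r^2$, that is,
$$|G|\lesssim\Lambda^{d-1}K^2/r.\tag{11}$$
For $d=5$, this is $O(T)$ by (10).

For $d\ge6$, write $r=\Lambda^{d-2}(K/\Lambda)^\vartheta$ with $\vartheta\ge0$. Then $T=K^{d/2}(\Lambda/K)^{\vartheta d/(d-2)}$. The right side of (11) equals $K^3(\Lambda/K)^{\vartheta+1}$, which is at most $T$ if $\vartheta\ge(d-2)/2$.

Suppose instead that $\vartheta<(d-2)/2$. We count affinely independent centres, in the spirit of [HY]. Put $j=\lfloor\vartheta+\eta\rfloor+1\le d-2$, and assume $|G|/K\ge C\Lambda^{j-1}$ with $C$ large.

On average, a point of $F$ lies on at least $|G|/K$ spheres, while a $(j-1)$-flat contains $O(\Lambda^{j-1})$ centres. By convexity, there are $\gtrsim|F|(|G|/K)^{j+1}$ ways to choose a point of $F$ and $j+1$ spheres through it with affinely independent centres. By (T5), there are at most $O(|G|^{j+1}\Lambda^{d-2-j+\epsilon})$ ways. So $(\Lambda/K)^{j-\vartheta}\lesssim\Lambda^\epsilon$, which is false for $\epsilon<\eta^2$. Therefore
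$$|G|\lesssim K\Lambda^{j-1}\lessapprox K^{1+\vartheta}(\Lambda/K)^\vartheta\le T.\qquad∎$$

Take $r\asymp\max(1,\alpha\Lambda^{d-2})$ in the proposition. It then says that, on a cube of side $O(\Lambda)$ with normalized measure, $A_\Lambda^*$ has restricted weak type $(p_d,\tau_d)$ with norm $O(\Lambda^\epsilon)$.

### Summing over scales

Let $E$ be a cube and let $f$ be supported in $3E$. For $x$ in a subset $E_0\subset E$, choose $n(x)\le\operatorname{side}(E)^2$. Call these data *$p$-admissible* if
$$\langle f\rangle_{3E,p}\le1\qquad\text{and}\qquad\langle f\rangle_{B(x,\rho),p}\le1\quad\text{for all }x\in E_0,\ \rho\ge\sqrt{n(x)}.$$

**Lemma 6.2.** *If $p>p_d$ and $1\le\tau<\nu p$, then $p$-admissible data satisfy*
$$\sum_{x\in E_0}|A_{n(x)}f(x)|^\tau\lesssim|E|.$$

*Proof.* We first prove this for $M_n$ in place of $A_n$, with $(p,\tau)=(p_d,\tau_d)$. Put $Z=SJ$. By Lemma 2.4, $|M^{S,J}_{n(x)}f(x)|\lesssim Z^{1+\epsilon}$.

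Given $\alpha>0$, split $f$ at the height $h$ defined by $CZ^{1+\epsilon}h^{1-p/p_0}=\alpha$. For large $C$, the pointwise bound in Lemma 2.4 shows that the large part of $f$ contributes at most $\alpha/2$. The $\ell^2$ bound for the small part gives
$$|\{x\in E_0:|M^{S,J}_{n(x)}f(x)|>\alpha\}|\lesssim\alpha^{-2}Z^{3-d+2\epsilon}(Z^{1+\epsilon}/\alpha)^\vartheta|E|,\qquad\vartheta=\frac{2-p}{p/p_0-1}.$$
As $p_0\to1$ we have $2+\vartheta\to d/2<\tau_d$. Fix $p_0$ with $2+\vartheta<\tau_d$, and integrate over $\alpha\lesssim Z^{1+\epsilon}$. This gives
$$\sum_{E_0}|M^{S,J}_{n(x)}f(x)|^{\tau_d}\lesssim Z^{\tau_d+1-d+O(\epsilon)}|E|.$$
The exponent is negative, so we can sum over $S$ and $J$.

Next let $\mathcal E_\Lambda f=\sup_{n\sim\Lambda^2}|(A_n-M_n)f|$, acting on a cube of side $9\Lambda$ with normalized measure. By Proposition 6.1 and the estimate just proved, it has restricted weak type $(p_d,\tau_d)$ with norm $O(\Lambda^\epsilon)$. By Proposition 2.5(c), it has $L^2$ norm $O(\Lambda^{-\delta})$. So it maps $L^p$ to $L^\tau$ with norm $O(\Lambda^{-\delta})$ whenever $(1/p,1/\tau)$ lies on the open segment from $(1/p_d,1/\tau_d)$ to $(1/2,1/2)$.

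For such $(p,\tau)$, cover $E$ by $O(|E|\Lambda^{-d})$ cubes $E'$ of side $\Lambda$. If $E'$ contains a point $x\in E_0$ with $n(x)\sim\Lambda^2$, then $\langle f\rangle_{9E',p}\lesssim1$. The part of $f$ outside $9E'$ contributes $O(\Lambda^{-1})$ at such points, because the kernel of $M_n$ is $O(|y|^{-d-1})$ for $|y|\ge4\Lambda$. Summing over $E'$ and $\Lambda$ proves the lemma on the segment.

Finally, $|A_nf|^t\le A_n(|f|^t)$ for $t\ge1$, so the case $(p,\tau)$ implies the case $(tp,t\tau)$. Together with Hölder's inequality, this covers the stated range. ∎

*Proof of Theorem B.* The sufficient conditions say that $p>p_d$ and $q'<\nu p$. Let $f,g\ge0$ be finitely supported. After a translation, their supports lie in one dyadic cube whose side exceeds the diameter of their union. Larger radii do not contribute to $\langle A_*f,g\rangle$.

For a dyadic cube $E$, put $A_Ef=\sup_{n\le\operatorname{side}(E)^2}A_nf$. Let $E_j$ be the maximal dyadic subcubes of $E$ with $\langle f\rangle_{3E_j,p}>C\langle f\rangle_{3E,p}$. For large $C$ they cover at most half of $E$.

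At each $x\in E$ choose a maximizing $n(x)$. Let $E_0$ be obtained from $E$ by removing the points $x\in E_j$ with $n(x)\le\operatorname{side}(E_j)^2$. By maximality of the $E_j$, a constant multiple of $f1_{3E}/\langle f\rangle_{3E,p}$ is $p$-admissible. Lemma 6.2 with $\tau=q'$ and Hölder's inequality give
$$\langle A_Ef,g1_E\rangle\le C'|E|\langle f\rangle_{3E,p}\langle g\rangle_{E,q}+\sum_j\langle A_{E_j}f,g1_{E_j}\rangle.$$
Iterating produces a sparse family of cubes. The standard passage to shifted dyadic grids replaces the triples $3E$ by a bounded number of sparse families. This proves sufficiency.

For necessity, note that a sparse family has $O(1)$ cubes of each dyadic size that contain the origin.

- For $f=1_{\{0\}}$ and $g=1_{B(0,\Lambda)}$, a sparse bound gives $\Lambda^2\lesssim\Lambda^{d-d/p}$. Hence $1/p\le(d-2)/d$.
- For $f=1_{\{|y|=\Lambda\}}$ and $g=1_{\{0\}}$, it gives $1\lesssim\Lambda^{d-2/p-d/q}$. Hence $2/(dp)+1/q\le1$. ∎
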